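\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\overline{\mathbb D}}
\renewcommand{\H}{\mathbb H}
\newcommand{\M}{\mathbb M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\seg}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gl}{gl}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\title{SLE partition functions as Virasoro blocks: sewing in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the partition functions of the continuum $O(n)$ model, a measure on systems of SLE arcs and loops, on bordered Riemann surfaces of arbitrary topology. For $\kappa\in(8/3,4)$ outside a set of Hausdorff dimension zero, the mass of each isotopy class is a sum of Virasoro conformal blocks. The modules that propagate are those of the first row of the Kac table, each accompanied by a Jones--Wenzl projector. The series converges when the necks of the surface are thin, and it determines the partition function on the whole Teichm\"uller space by analytic continuation. This extends Cardy's annulus formula to every bordered surface and proves the open-channel conformal bootstrap for the model in all genera.
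\end{abstract}

\tableofcontents

\section{Introduction}

The first row of the Kac table consists of the irreducible highest-weight Virasoro modules $V_0,V_1,V_2,\dots$ with central charge and weights
$$c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},\qquad h_j=\frac{j(2j+4-\kappa)}{2\kappa}.$$
In boundary Conformal Field Theory, $V_j$ describes $j$ interfaces issued from one boundary point in the $O(n)$ model with $n=-2\cos(4\pi/\kappa)$. We write $h=h_1$, $\psi$ for the highest-weight vector of $V_1$, and $V_j[k]$ for the level $k$ subspace of $V_j$.

Dub\'edat \cite{Dub} showed that the partition function of Schramm--Loewner Evolution (SLE) on a bordered Riemann surface, if locally bounded, satisfies the null vector equation of $V_1$. This equation has infinitely many solutions once the surface is not a disk. Conformal Field Theory predicts which one occurs: the partition function should be obtained from correlators in the disk by summing over intermediate states. We prove this prediction.

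\paragraph{Partition functions.}
Fix $\kappa\in(8/3,4)$. Let $\Sigma$ be a compact bordered Riemann surface with an even number, possibly zero, of marked boundary points $x$. A \emph{lamination} $\lambda$ is an isotopy class of finite systems $\gamma$ of disjoint simple curves, consisting of arcs that pair the marked points and of non-contractible loops. Localization in path space gives an SLE measure $\mu_\Sigma$ on such systems (Section \ref{ss:arcs}).

Let $\nu_\Sigma$ be the Brownian loop measure. Let $p(\Sigma)$ be the probability that every cluster of the loop soup of intensity $\frac c2\nu_\Sigma$ lies in a closed topological disk inside $\Sigma$. The partition functions are
$$Z_\lambda(\Sigma;x)=\int_{\gamma\in\lambda}p(\Sigma\setminus\gamma)\,d\mu_\Sigma(\gamma),\qquad
\hat Z_\lambda=e^{\frac c2\nu_\Sigma(\text{non-contractible loops})}Z_\lambda .$$
The factor $p$ expresses that the model has no non-contractible loop besides those of $\gamma$. If $\lambda$ cuts $\Sigma$ into disks, it equals $1$, and $Z_\lambda$ is the multiple SLE partition function of \cite{Dub}. At the other extreme, $Z_\varnothing=p(\Sigma)$. We collect these numbers in the formal sums $\cZ=\sum_\lambda Z_\lambda\,\lambda$ and $\hat\cZ=\sum_\lambda\hat Z_\lambda\,\lambda$.

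The prefactor in $\hat Z_\lambda$ is explicit. By \cite{WX} it equals $\prod_\ell\prod_{k\ge1}(1-e^{-k\ell})^{-c/2}$, where $\ell$ runs over the lengths of the oriented primitive closed geodesics of the complete hyperbolic metric.

\paragraph{Sewing.}
Take finitely many copies of the upper half-plane $\H$. On their boundaries, mark distinct points $x$ and $a_e,b_e$, with $e$ in a finite set. For small $q_e>0$, remove the half-disks of radius $\sqrt{q_e}$ around $a_e$ and $b_e$, and glue by $(z-a_e)(z'-b_e)=-q_e$. Call the resulting surface $\Sigma_q$. Our main result (Theorem \ref{Thm:main}) is the convergent expansion
\begin{equation}\label{eq:main}
\hat\cZ(\Sigma_q;x)=\sum_{(j_e),(k_e)}\ \prod_e q_e^{h_{j_e}+k_e}\ \sum_{(v_e)}\ \gl\bigotimes_{\text{half-planes}}\Big\langle\prod\psi(x_i)\prod v_e(a_e)\prod v_e^*(b_e)\Big\rangle .
\end{equation}
Here $j_e,k_e\ge0$, and $v_e,v_e^*$ run over bases of $V_{j_e}[k_e]$ that are dual for the two-point function. Each bracket is a genus zero correlator of the insertions lying in one half-plane. Its value is a linear combination of planar diagrams, with $j_e$ strands at $a_e$ and at $b_e$ carrying a Jones--Wenzl projector. The map $\gl$ joins these strands through the necks and replaces each contractible loop by the factor $n$.

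The genus zero correlators are known Coulomb gas integrals and their derivatives, so the right-hand side is explicit. Every topological type arises as some $\Sigma_q$. We also show that $\hat Z_\lambda$ is real-analytic, so \eqref{eq:main} determines it for every complex structure.

The projectors have poles at rational $\kappa$. We assume throughout that, for some $C$,
\begin{equation}\label{eq:dioph}
\operatorname{dist}(4k/\kappa,\Z)\ge e^{-Ck}\qquad\text{for all }k\ge1 .
\end{equation}
This holds for every algebraic irrational $\kappa$, and fails only on a set of Hausdorff dimension zero. We do not treat rational $\kappa$, where logarithms are expected.

\paragraph{Cutting.}
The model comes with no Hilbert space in which to insert a basis of states. We cut the surface instead along a random set, formed by the pieces of curves that meet a crosscut. The measure describing this set turns out not to depend on the rest of the surface, nor on how the pieces are connected outside. After an operator product expansion, it becomes a tensor in $\prod_{j,k,k'}V_j[k]\otimes V_j[k']$ that is the same in every topology. It can therefore be computed by cutting a disk.

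For convergence, we show that correlators with $N$ strands grow at most like $e^{CN^2}$ at complex points, while $N$ strands cross a collar of length $T$ with probability at most of order $e^{-\beta TN^2}$.

Section 2 contains what we need in genus zero. Section 3 defines the measures and proves the cutting formula. Section 4 derives \eqref{eq:main}. Two estimates are proved in the appendices.

\paragraph{Discussion.}
The measures $\mu_\Sigma$ are due to Kontsevich--Suhov \cite{KS}, Lawler \cite{Law} and Dub\'edat \cite{Dub} for arcs, and to Zhan \cite{Zloop} for loops. The weight $p(\Sigma\setminus\gamma)$ is among the modifications allowed in \cite[Section 5.2]{Dub}. In an annulus, the corresponding conditioning defines the Conformal Loop Ensemble (CLE) of \cite{SWW}.

For an annulus without marked points, \eqref{eq:main} is Cardy's formula \cite{Car}. It was proved by Ang, Remy and Sun \cite{ARS}, and rederived by Jin, Sun and Wu \cite{JSW}. A closed-channel bootstrap for CLE four-point functions on the sphere is obtained in \cite{Boot}, which also indicates that its tools can extend to higher genus. For Liouville theory, the bootstrap on all surfaces is proved in \cite{GKRV,GRW}. We use none of these results.

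The state space in \eqref{eq:main} is the one predicted from spin chains \cite{RS}. Roux, Jacobsen and Saleur \cite{RJS} conjecture sewing formulas in every genus for bulk fields, built from periodic Jones--Wenzl projectors, and note that the ordinary projectors should appear in the boundary theory. Formula \eqref{eq:main} is the boundary form of that prediction.

Partial explorations of CLE in a disk, similar to our cut, are studied in \cite{AMY}. The value of $n$ was first derived from CLE by Miller and Werner \cite{MW}; Section \ref{ss:weight} recovers it by another argument. Super-exponential bounds on CLE crossing numbers appear in \cite{BW}, but we need Gaussian ones. The Virasoro operators attached to hulls are those of Bauer and Bernard \cite{BB}. The tube in Lemma \ref{Lem:tube} is borrowed from the theory of Wightman functions.

\section{Genus zero}

We first recall the correlators in the half-plane, and then bound them uniformly in the number of points. Constants $C$ depend only on $\kappa$. Constants $C'$ may also depend on fixed geometric data, but not on the hulls introduced below or on their number of marked points. Linear combinations of diagrams or laminations carry the $\ell^1$ norm.

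\subsection{Correlators}

Let $\Hom(j,N)$ be the span of the Temperley--Lieb diagrams from $j$ points to $N$ points, a closed loop being worth $n$. The link patterns on $N$ points are a basis of $\Hom(0,N)$. We write $e_i$ for the cup-cap diagram on the points $i,i+1$.

Since $\kappa$ is irrational, this category is semisimple. Its simple objects are the Jones--Wenzl projectors $P_j\in\Hom(j,j)$, and
\begin{equation}\label{eq:schur}
P_{j'}\Hom(j,j')P_j=\delta_{jj'}\,\C P_j .
\end{equation}
Put $W(j,N)=\Hom(j,N)P_j$, which vanishes unless $j\in\{N,N-2,\dots\}$. Gluing along $P_j$ embeds $W(j,N)\otimes W(j,N')$ in $\Hom(N,N')$.

Let $\Pi_j\in\Hom(N,N)$ be the central idempotent that acts on $W(j',N)$ as $\delta_{jj'}$. When it is applied to $N$ consecutive points of any link pattern,
\begin{equation}\label{eq:proj}
\|\Pi_j\|\le e^{CN^2}.
\end{equation}
Indeed, let $\Omega$ be a circle surrounding the $N$ strands, with its $2N$ crossings resolved by the Kauffman relation with parameter $e^{2i\pi/\kappa}$. It has norm at most $C^N$, and acts on $W(j,N)$ as $f_j=-2\cos(4\pi(j+1)/\kappa)$ \cite{KL}. Hence $\Pi_j=\prod_{j'\ne j}(\Omega-f_{j'})/(f_j-f_{j'})$, with $j'\in\{N,N-2,\dots\}$. Each denominator has modulus $4|\sin(4\pi k/\kappa)\sin(4\pi k'/\kappa)|$ for integers $1\le k,k'\le N+1$. By \eqref{eq:dioph} this is at least $e^{-CN}$.

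To vectors $v_i\in V_{j_i}$ and real points $x_1<\dots<x_m$ is associated a correlator $\langle v_1(x_1)\cdots v_m(x_m)\rangle$. It is a combination of link patterns on $j_1+\dots+j_m$ points, with $P_{j_i}$ applied to the $i$-th group. Correlators satisfy the Virasoro Ward identities, with $L_{-1}$ acting as differentiation. They are thus defined in any simply connected domain, given local coordinates at the insertions. We write $\psi(x)$ for $\prod\psi(x_i)$, and use the following known properties.

\begin{enumerate}
\item[(G1)] $\langle\psi(x)\rangle=\cZ(x):=\sum_\alpha Z_\alpha(\H;x)\,\alpha$, the sum being over link patterns.
\item[(G2)] For $y_1<\dots<y_N$ there are $u^0_{j,k}(y)\in W(j,N)\otimes V_j[k]$ such that
$$\eps^{Nh}\psi(a+\eps y_1)\cdots\psi(a+\eps y_N)=\sum_{j,k}\eps^{h_j+k}\,u^0_{j,k}(y)(a).$$
This holds inside any correlator, in any local coordinate, and for several clusters at once, with absolute convergence for small $\eps$. Moreover $u^0_{N,0}\ne0$. For $N=2$, $u^0_{0,2}$ is a non-zero multiple of the stress tensor $\mathsf T=L_{-2}\mathbf 1$.
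\item[(G3)] $\cZ$ continues analytically along every path of distinct complex points. Near a simple collision it has the form $\delta^{-2h}f+\delta^{2/\kappa}g$, with $\delta=x_{i+1}-x_i$ and $f,g$ holomorphic. Exchanging $x_i$ and $x_{i+1}$ by a half-turn acts as $e^{\pm2i\pi/\kappa}+e^{\mp2i\pi/\kappa}e_i$, which has norm at most $3$.
\end{enumerate}

These statements are read from the literature as follows. The $V_j$ and their intertwining operators form a ribbon category equivalent to that of finite-dimensional type I modules of $U_q(\mathfrak{sl}_2)$ at $q=e^{4i\pi/\kappa}$ \cite[Theorem 1.1]{Ko}; see also \cite{CJORY}. This is the Temperley--Lieb category above. The correlators are vacuum matrix elements of products of intertwining operators, and are computed in \cite{KK}. Properties (G2) and (G3) are their associativity and braiding, with convergence from \cite{Hu,KK,Mo}. Normalize the cup by $\psi(x)\psi(y)\sim(y-x)^{-2h}$. The components of $\langle\psi(x)\rangle$ then have the null vector equations, covariance, power-law growth and asymptotics that characterize the pure partition functions \cite{FK,KP}. These are the masses of multiple SLE \cite{PW}, which gives (G1).

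Define a bilinear form on $V_j$ by $\langle v(0)w(\infty)\rangle=(v,w)P_j$, with the coordinate $-1/z$ at infinity. It is non-degenerate and satisfies $(L_mv,w)=(-1)^m(v,L_{-m}w)$. Dual bases refer to this form. We need two consequences of (G2).

First, \eqref{eq:main} holds for two half-planes joined by a single neck $zz'=-q$, with marked points $x$ in the first and $x'$ in the second:
\begin{equation}\label{eq:sew0}
\cZ(\Sigma_q;x,x')=\sum_{j,k}q^{h_j+k}\sum_{v}\gl\big(\langle\psi(x)v(0)\rangle\otimes\langle\psi(x')v^*(0)\rangle\big).
\end{equation}
To see this, apply (G2) to the cluster $-q/x'$. Each coefficient is determined by its correlators with the vectors $w(\infty)$, and in the coordinate $z'$ these are $\langle\psi(x')w(0)\rangle$.

Second, \emph{correlators separate states}: if $v\in V_j[k]$ and $\langle\psi(x)v(0)\rangle=0$ for all finite sets $x$, then $v=0$. Indeed, by fusing points of $x$ we obtain the correlators of $v$ with a highest-weight vector of $V_j$ and any number of stress tensors. Contour integrals then produce all descendants, so $(v,\cdot)=0$.

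\subsection{Bounds at real and complex points}

For distinct $z_1,\dots,z_N\in\C$, let $B(z)$ be the maximum over all pairings of $\prod_{\text{pairs}}|z_i-z_l|^{-2h}$. If $N$ is odd, one point is left unpaired, and $\cZ$ is understood with an additional point at infinity. For real points,
\begin{equation}\label{eq:real}
C^{-N}B(y)\le\|\cZ(y)\|\le2^NB(y).
\end{equation}
The upper bound follows from the inequality $Z_\alpha\le\prod_{\{i,l\}\in\alpha}|y_i-y_l|^{-2h}$ of \cite{PW}.

For the lower bound, scale so that the closest pair is $\pm1$, and let $y'$ be the other points. The triangle inequality shows that forcing $\pm1$ to be paired changes $B$ by at most a factor $3^{2h}$, so $B(y)\le CB(y')$. With positive probability, the SLE from $-1$ to $1$ stays in $2\D$. Its uniformizing map then contracts the distances between points of $y'$, and has derivative at least $1-4/y_i^2$ at $y_i$. The product of these derivatives is bounded below, because the points are $2$ apart. So $\|\cZ(y)\|\ge C^{-1}\|\cZ(y')\|$, and we conclude by induction.

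\begin{Lem}\label{Lem:tube}
For $N$ even, $\|\cZ(z)\|\le e^{CN^2}B(z)$ on the tube $\{\Re z_1<\dots<\Re z_N\}$. After continuation along a path on which the order of the real parts changes by $m$ transpositions, the same bound holds with an additional factor $3^m$.
\end{Lem}

\begin{proof}
Put $u=-\Im z$, $v=\Re z$ and $r_{il}=-(u_i-u_l)/(v_i-v_l)$. By continuity we may assume that the $r_{il}$ are distinct. For $\zeta\in\H$ the points $u+\zeta v$ are distinct. Consider
$$G(\zeta)=\cZ(u+\zeta v)\prod_{i<l}\Big(\frac{\zeta-r_{il}}{\zeta+\mathrm i}\Big)^{2h},$$
with the branch of $\cZ$ that is real for large $\zeta>0$. The function $G$ is bounded on $\H$, by (G3) near the $r_{il}$ and by homogeneity near infinity.

As $\zeta$ decreases along $\R$, each pair of points is exchanged once. By (G3) and \eqref{eq:real}, $\|\cZ(u+\zeta v)\|\le e^{CN^2}B(u+\zeta v)$ for real $\zeta$. For such $\zeta$,
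$$\frac{|\zeta-r_{il}|}{|\zeta+\mathrm i|}\le|\mathrm i-r_{il}|,\qquad
\frac{|\zeta-r_{il}|}{|\zeta+\mathrm i|}\cdot\frac1{|u_i-u_l+\zeta(v_i-v_l)|}\le\frac1{|v_i-v_l|}=\frac{|\mathrm i-r_{il}|}{|z_i-z_l|}.$$
Use the second inequality for the pairs that realize $B(u+\zeta v)$, and the first for all other pairs. This gives $\|G\|\le e^{CN^2}B(z)\prod|\mathrm i-r_{il}|^{2h}$ on $\R$, hence at $\zeta=\mathrm i$. Since $u+\mathrm iv=\mathrm iz$, homogeneity gives $\|G(\mathrm i)\|=\|\cZ(z)\|\prod(|\mathrm i-r_{il}|/2)^{2h}$. This proves the first claim, and the second follows from (G3).
\end{proof}

\subsection{Hulls}

For disjoint closed sets $K_i$ in a surface $\Sigma$, let $\nu_\Sigma(K_1;K_2)$ be the mass of the Brownian loops meeting both $K_1$ and $K_2$. More generally, let
$$\Lambda_\Sigma(K_1,\dots,K_m)=\int\big(\#\{i:\text{the loop meets }K_i\}-1\big)_+\,d\nu_\Sigma .$$

A \emph{pointed hull} $\xi$ of radius $\rho\ge1$ is a hull $A\subset\rho\D$ of $\H$, together with $N_\xi$ prime ends of $\H\setminus A$ located in $\rho\D$. Let $g_A:\H\setminus A\to\H$ be the conformal map with $g_A(z)=z+o(1)$ at infinity. It provides local coordinates at these prime ends, and sends them to points $y\in[-2\rho,2\rho]^{N_\xi}$. We put $B(\xi)=B(y)$.

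Let $\xi_1,\dots,\xi_m$ be pointed hulls of radius $\rho$. Let $M_i$ be automorphisms of $\H$ such that the disks $M_i(\rho\D)$ are bounded, disjoint, and avoid some given points $x$. Define
\begin{equation}\label{eq:F}
F=e^{\frac c2\Lambda_\H(M_1A_1,\dots,M_mA_m)}\ \cZ\Big(\H\setminus\bigcup M_iA_i\Big).
\end{equation}
The marked points are $x$, with the coordinate $z$, and the prime ends of the hulls, with the coordinates $g_{A_i}\circ M_i^{-1}$. Let $N$ be their total number.

\begin{Prop}\label{Prop:hull}
\begin{enumerate}
\item There are vectors $u_{j,k}(\xi)\in W(j,N_\xi)\otimes V_j[k]$, depending only on $\xi$, with the following property. Given distinct real points $a_i$ and $x$, there is $r=r(a,x,\rho)>0$ such that, for $M_i(z)=a_i+\eps_iz$ and $0<\eps_i<r$,
$$F=\sum_{(j_i),(k_i)}F_{j,k}\prod_i\eps_i^{h_{j_i}+k_i},\qquad F_{j,k}=\Big\langle\psi(x)\prod_iu_{j_i,k_i}(\xi_i)(a_i)\Big\rangle,$$
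and $\|F_{j,k}\|\le C'e^{CN^2}\prod_iB(\xi_i)\,r^{-h_{j_i}-k_i}$.
\item For every admissible real $(M,x)$ and every $\delta>0$, $F$ extends holomorphically to a complex neighborhood of $(M,x)$ that does not depend on the hulls. On it, $\|F\|\le C'e^{\delta N^2}\prod_iB(\xi_i)$.
\end{enumerate}
\end{Prop}

The proof is in Appendix \ref{app:hull}.

\section{SLE measures}

This section decomposes the model along a crosscut. Its identities are between non-negative measures, so they require no prior knowledge of finiteness.

\subsection{Arcs and loops}\label{ss:arcs}

In a simply connected domain $D$, let $\mu_D^{x,y}$ be the law of chordal SLE$_\kappa$ multiplied by $H_D(x,y)^h$. Here $H$ is the Poisson excursion kernel, normalized by $H_\H(x,y)=(x-y)^{-2}$. Localization \cite[Section 5.2]{Dub} extends $\mu^{x,y}$ to all bordered surfaces, and we sum it over isotopy classes. It has weight $h$ in the local coordinates at $x$ and $y$, and it is reversible \cite{Zrev}. If $\Sigma'\subset\Sigma$ agrees with $\Sigma$ near the endpoints, then
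\begin{equation}\label{eq:restr}
d\mu_{\Sigma'}(\gamma)=\mathbf 1_{\gamma\subset\Sigma'}\,e^{\frac c2\nu_\Sigma(\gamma;\Sigma\setminus\Sigma')}\,d\mu_\Sigma(\gamma).
\end{equation}
At a stopping time $\tau$ before the end of the curve, it disintegrates as \cite[Section 5.4.1]{Dub}
\begin{equation}\label{eq:markov}
\mu_\Sigma^{x,y}(d\gamma)=\mu^x_{\Sigma,\tau}(d\gamma^\tau)\,\mu_{\Sigma\setminus\gamma^\tau}^{\gamma_\tau,y}(d\gamma').
\end{equation}

The stopped measure satisfies \eqref{eq:restr} and \emph{does not depend on $y$}. In $\H$, with the Loewner coordinate at the tip, it is the law of stopped SLE aimed at infinity. Formula \eqref{eq:markov} is then the usual change of target, and \eqref{eq:restr} is the restriction martingale of \cite{LSW}. The general case follows by localization.

The SLE loop measure $\mu^\circ_\Sigma$ \cite{Zloop} is conformally invariant and satisfies \eqref{eq:restr}. We fix its normalization in Lemma \ref{Lem:seg}. For a system of curves we set
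$$\mu_\Sigma(d\gamma_1,\dots,d\gamma_k)=\mu_\Sigma(d\gamma_1)\,\mu_{\Sigma\setminus\gamma_1}(d\gamma_2)\cdots=\mathbf 1_{\text{disjoint}}\,e^{\frac c2\Lambda_\Sigma(\gamma_1,\dots,\gamma_k)}\prod_i\mu_\Sigma(d\gamma_i).$$
The last expression shows that the order is irrelevant. Loops are unlabelled, so we divide by the factorial of their number.

\subsection{Segments}

Let $R\subset\Sigma$ be open. A \emph{segment} of a curve $\gamma$ is a subarc $\eta$, with distinct endpoints in the interior of $\Sigma$, whose interior is a component of $\gamma\cap R$. Its two \emph{tips} are prime ends of $\Sigma\setminus\eta$. \emph{Marking} a segment means taking the product of a measure on curves with the counting measure on their segments.

\begin{Lem}\label{Lem:seg}
There is a conformally invariant family of $\sigma$-finite measures $\seg_\Sigma$ on segments, of weight $-h$ at the tips and satisfying \eqref{eq:restr}, with the following properties.
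\begin{enumerate}
\item Marking a segment under $\mu^{x,y}_\Sigma$ gives $\seg_\Sigma(d\eta)\,\mu_{\Sigma\setminus\eta}(d\gamma_1,d\gamma_2)$. Here $\gamma_1,\gamma_2$ join $x,y$ to the tips, in either order.
\item For a suitable normalization of $\mu^\circ$, marking a segment under $\mu_\Sigma^\circ$ gives $\seg_\Sigma(d\eta)\,\mu_{\Sigma\setminus\eta}(d\gamma')$, where $\gamma'$ joins the tips.
\end{enumerate}
\end{Lem}

\begin{proof}
1. Write the curve as $\gamma_1$, then $\eta$, then $\gamma_2$. The times at which it completes a segment are exhausted by countably many stopping times. Summing \eqref{eq:markov} over them, the marked measure is $P^x_\Sigma(d\gamma_1,d\eta)\,\mu_{\Sigma\setminus(\gamma_1\cup\eta)}(d\gamma_2)$. The measure $P_\Sigma^x$ satisfies \eqref{eq:restr} and does not depend on $y$. Reversibility gives a second such expression, starting from $y$. Cancelling their common factor $\exp(\frac c2\nu_{\Sigma\setminus\eta}(\gamma_1;\gamma_2))$, we obtain
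\begin{equation}\label{eq:twosides}
P^x_\Sigma(d\gamma_1,d\eta)\,\mu_{\Sigma\setminus\eta}(d\gamma_2)=P^y_\Sigma(d\gamma_2,d\eta)\,\mu_{\Sigma\setminus\eta}(d\gamma_1)\qquad\text{on }\{\gamma_1\cap\gamma_2=\varnothing\}.
\end{equation}

The two halves of the curve can now be taken in different surfaces. Consider a path $\gamma_1\cup\eta$ in $\Sigma_1$ and a path $\eta\cup\gamma_2$ in $\Sigma_2$, the two surfaces being identified near $\eta$. Choose thin neighborhoods $V$ of $\eta$ and $G_i$ of $\gamma_i$, with piecewise smooth boundaries, such that $\overline{G_1}\cap\overline V$ and $\overline{G_2}\cap\overline V$ are disjoint. Glue $G_1\cup V$ to $V\cup G_2$ along $V$.

Apply \eqref{eq:twosides} on the glued surface, to paths with $\eta\subset V$ and $\gamma_i\subset G_i$. For these paths disjointness is automatic. Return to $\Sigma_1$ and $\Sigma_2$ using \eqref{eq:restr}. With $\tilde P_\Sigma=e^{\frac c2\nu_\Sigma(\eta;\Sigma\setminus V)}P_\Sigma$, the result is
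$$\tilde P^x_{\Sigma_1}(d\gamma_1,d\eta)\,\mu_{\Sigma_2\setminus\eta}(d\gamma_2)=\tilde P^y_{\Sigma_2}(d\gamma_2,d\eta)\,\mu_{\Sigma_1\setminus\eta}(d\gamma_1).$$

For $\eta$ close to the given segment, the arcs $\gamma_2\subset G_2$ have positive mass. Integrating them out against a positive integrable weight gives
$$\tilde P^x_{\Sigma_1}(d\gamma_1,d\eta)=\seg_V(d\eta)\,\mu_{\Sigma_1\setminus\eta}(d\gamma_1),$$
where $\seg_V$ is defined from $(\Sigma_2,y,G_2)$ alone. Thus $\seg_V$ does not depend on $(\Sigma_1,x,G_1)$. By the last display it does not depend on $(\Sigma_2,y,G_2)$ either. Exchanging the two halves shows that it is invariant under reversal of $\eta$. Countably many such neighborhoods cover the path space, so these local measures patch to the required family.

2. On the sphere, root the loop at a point of $\eta$ sampled from Minkowski content, and explore from the root in both directions until the exit from $R$. By the Markov property and reversibility of the rooted loop measure \cite[Theorems 4.1 and 4.2]{Zloop}, the rest is a chordal SLE. So the marked measure is $\seg^\circ(d\eta)\mu(d\gamma')$ for some $\seg^\circ$. By restriction the same holds in $\H$.

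Mark a second segment in $\H$, relative to any other open set, and apply part 1 to $\gamma'$. The two markings can be made in either order. Hence $\seg^\circ(d\eta_1)\seg(d\eta_2)=\seg(d\eta_1)\seg^\circ(d\eta_2)$ on disjoint pairs. Any two segments avoid some small disk, and the segments inside that disk have positive mass. So $\seg^\circ$ is a constant multiple of $\seg$, and we normalize the constant to be $1$. Every simple loop on a surface has an annular neighborhood that embeds in $\H$, so \eqref{eq:restr} gives the general case.
\end{proof}

\subsection{Loop ensembles}

Consider the loop soup of intensity $\frac c2\nu$ in a disk. Sheffield and Werner \cite{SW} show that its clusters stay at positive distance from each other and from the boundary, and that their outer boundaries are simple loops. The outermost of these form a CLE$_\kappa$. The number of clusters crossing a given annulus has exponential tails. On a surface, only finitely many Brownian loops exceed a given size, so the same local properties hold for the clusters that lie in disks.

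Let $E(\Sigma)$ be the event defining $p(\Sigma)$. On this event, take the outer boundaries of the outermost clusters, and fill each with an independent nested CLE. This gives a measure of mass $p(\Sigma)$ on locally finite families of contractible loops.

Let $I_\Sigma$ be the intensity measure of the outer boundaries $\ell$ of all clusters that lie in disks. Whether $\ell$ is such a boundary is decided by the Brownian loops meeting the closed disk that it bounds. So, given $\ell$, the loops outside $\ell$ form a soup in its exterior.

If this disk lies in $\Sigma'\subset\Sigma$, then $\ell$ is a cluster boundary in $\Sigma$ exactly when it is one in $\Sigma'$ and no Brownian loop meets both $\ell$ and $\Sigma\setminus\Sigma'$. Hence $I$ satisfies \eqref{eq:restr}. It is also conformally invariant, and finite on the loops that wind around a given relatively compact annulus. In simply connected domains, these three properties characterize the multiples of $\mu^\circ$ \cite{BJ,CG}. Therefore
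$$I_\Sigma=\theta\,\mu^\circ_\Sigma\quad\text{on contractible loops, for some }\theta=\theta(\kappa)\in(0,\infty).$$
We shall see in Section \ref{ss:weight} that $\theta=n$.

Define a measure $\M_\Sigma$ on configurations of curves as follows. Sample a system $\gamma$ of arcs and non-contractible loops from $\mu_\Sigma$, with an additional weight $\theta$ per loop. Then add the contractible loops in $\Sigma\setminus\gamma$, on the event $E(\Sigma\setminus\gamma)$. The class $\lambda$ has mass $\theta^{\#\text{loops}(\lambda)}Z_\lambda$.

Marking an arc under $\M_\Sigma$ gives $\mu_\Sigma(d\gamma)\M_{\Sigma\setminus\gamma}$, and marking a loop gives $\theta\mu_\Sigma^\circ(d\ell)\M_{\Sigma\setminus\ell}$. For arcs and non-contractible loops this is the definition. For a contractible $\ell$, let $\ell_1,\dots,\ell_k=\ell$ be the nested contractible loops leading to it, listed from the outside in. Apply the description of $I$ to each in turn. This yields a factor $\theta\mu^\circ$ for each $\ell_i$, and the event $E$ outside $\ell_1$ and between consecutive loops. It is the claimed formula, because $\ell_1,\dots,\ell_{k-1}$ are exactly the loops that become non-contractible when $\ell$ is removed.

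Together with Lemma \ref{Lem:seg}, this shows that marking a segment under $\M_\Sigma$ gives
\begin{equation}\label{eq:palm}
\seg_\Sigma(d\eta)\ \theta^{\mathbf 1\{\text{the tips are joined to each other}\}}\ \M_{\Sigma\setminus\eta},
\end{equation}
where the tips are added to the marked points.

\subsection{Cutting}

A \emph{collar} is a copy of $U=\{z\in\H:e^{-2T}<|z|<e^{2T}\}$ in $\Sigma$, whose straight sides lie on $\partial\Sigma$ away from the marked points. It contains $R=\{z\in\H:e^{-T}<|z|<e^T\}$ and the unit half-circle $\sigma$. Fix finitely many disjoint collars, indexed by $e$, and write $U,R,\sigma$ for the corresponding unions.

In a configuration, finitely many segments $\eta_1,\dots,\eta_k$ meet $\sigma$. Since SLE does not bounce off a given circle, they are almost surely disjoint, and every other curve that meets $\sigma$ is a loop contained in $R$. Let $K$ be the closure of the union of $\sigma$, the $\eta_i$, and the disks bounded by these loops. We call $\omega=(K,\{\eta_i\})$ the \emph{cut}.

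Apply \eqref{eq:palm} $k$ times, and put $\Sigma'=\Sigma\setminus\bigcup\eta_i$. The segments receive the measure $\frac1{k!}\seg_\Sigma(d\eta_1)\seg_{\Sigma\setminus\eta_1}(d\eta_2)\cdots$, and each loop containing some of them receives a factor $\theta$. The rest has the measure $\M_{\Sigma'}$, restricted to the event that its curves meeting $\sigma$ are loops in $R$.

Let $m^0_{\Sigma'}$ be the law of $K$ for the soup in $\Sigma'$, restricted to the event that the clusters meeting $\sigma$ have their closures in $R$. If $\gamma$ is the system of arcs and non-contractible loops in $\Sigma'$, the argument used for $I$ gives
$$m^0_{\Sigma'\setminus\gamma}(dK)=\mathbf 1_{K\cap\gamma=\varnothing}\,e^{\frac c2\nu_{\Sigma'}(K;\gamma)}\,m^0_{\Sigma'}(dK).$$
By \eqref{eq:restr}, it follows that $\mu_{\Sigma'}(d\gamma)\,m^0_{\Sigma'\setminus\gamma}(dK)=m^0_{\Sigma'}(dK)\,\mu_{\Sigma\setminus K}(d\gamma)$. Given $K$ and $\gamma$, the remaining Brownian loops form a soup in $\Sigma\setminus(K\cup\gamma)$, and $E(\Sigma'\setminus\gamma)$ becomes the event $E$ for that soup. So the configuration outside $K$ has the measure $\M_{\Sigma\setminus K}$.

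Let $m_\Sigma(d\omega)$ be the product of the measure on the segments with $m^0_{\Sigma'}$, summed over $k$. Each factor satisfies \eqref{eq:restr}. Let $\gl_\omega$ complete a lamination of $\Sigma\setminus K$ by the segments, and replace each contractible loop by $\theta$. We have proved the following.

\begin{Prop}\label{Prop:cut}
With the tips added to the marked points of $\Sigma\setminus K$,
$$\cZ(\Sigma)=\int\gl_\omega\cZ(\Sigma\setminus K)\,m_\Sigma(d\omega),\qquad m_\Sigma(d\omega)=e^{-\frac c2\nu_\Sigma(K;\Sigma\setminus U)}\prod_em_{U_e}(d\omega_e).$$
\end{Prop}

The components of $\Sigma\setminus K$ that lie inside $R$ are unmarked disks, and contribute a factor $1$.

Write $m_T=m_\H$ for the standard collar in $\H$. Its cut determines two pointed hulls $\xi,\xi'$ of radius $e^T$. The first is the complement of the unbounded component of $\H\setminus K$, pointed at the tips. The second is obtained in the same way after the map $z\mapsto-1/z$. The segments form a planar diagram between the two sets of tips.

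Let $N(\omega)$ be the number of tips and $B(\omega)=B(\xi)B(\xi')$. Then $\|\gl_\omega\|\le C^{N(\omega)}$. The following estimate is proved in Appendix \ref{app:tail}.

\begin{Prop}\label{Prop:tail}
There is $\beta=\beta(\kappa)>0$ such that $\int e^{\beta TN(\omega)^2}B(\omega)\,m_T(d\omega)<\infty$ for every $T>0$.
\end{Prop}

\section{Sewing}

We now cut every neck, expand the resulting genus zero partition functions, and identify the coefficients.

\subsection{Reduction to half-planes}

Take finitely many copies of $\H$, with automorphisms $M_i$ as in \eqref{eq:F} for $\rho=e^{2T}$, grouped in pairs $e=(i,i')$. Remove the images of the unit half-disk, and glue $M_i(z)$ to $M_{i'}(-1/z)$. We may assume that the resulting surface $\Sigma$ is connected. The hyperbolic metrics glue to a complete one, so $\Sigma=\H/\Gamma$. Every bordered surface arises in this way for some $T>0$, as one sees by cutting it into a disk along disjoint geodesics.

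Each cut $\omega_e$ supplies the pointed hulls $\xi_i,\xi_{i'}$, so each half-plane carries a function $F$. We claim that
\begin{equation}\label{eq:reduce}
\hat\cZ(\Sigma;x)=\int\gl_\omega\Big(\bigotimes_{\text{half-planes}}F\Big)\prod_em_T(d\omega_e).
\end{equation}
By Proposition \ref{Prop:cut}, applied to $\Sigma$ and to $\H$, this amounts to
\begin{equation}\label{eq:anomaly}
\nu_\Sigma(\text{non-contractible})-\nu_\Sigma(K;\Sigma\setminus U)+\sum_e\nu_\H(K_e;\H\setminus U_e)=\sum_{\text{half-planes}}\Lambda_\H .
\end{equation}

Non-contractible loops meet $K$ and leave $U$, so they cancel on the left. Contractible loops are the loops of $\H$ modulo $\Gamma$. Suppose that such a loop meets $t$ lifts of the sets $K_e$. If it lies in a lift of a collar, then $t\le1$ and it is not counted on the left. Otherwise it is counted $t-\min(t,1)$ times. In both cases the count is $(t-1)_+$.

The lifts of the $K_e$ are the edges of a tree, whose vertices are the lifts of the half-plane pieces. The edges met by the loop form a subtree. A vertex of degree $d$ in this subtree contributes $d-1$ to the right side, and $\sum(d-1)=2t-(t+1)=t-1$ when $t\ge1$. This proves \eqref{eq:anomaly}.

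Apply Proposition \ref{Prop:hull}(2) with $\delta$ small in terms of $T$ and the number of necks. By Proposition \ref{Prop:tail}, the integral \eqref{eq:reduce} converges in norm, uniformly on a complex neighborhood of $(M,x)$. Thus $\hat\cZ$ has finite norm and is real-analytic on Teichm\"uller space.

From now on we consider $\Sigma_q$, for which $M_i(z)=a_e+\sqrt{q_e}\,z$ and $M_{i'}(z)=b_e+\sqrt{q_e}\,z$. The constant $C$ in Proposition \ref{Prop:hull}(1) depends neither on $\rho$ nor on $x$. We first choose $T$ so large that Proposition \ref{Prop:tail} absorbs the factors $e^{CN^2}$. This choice depends only on $\kappa$ and the number of necks. We then take the $q_e$ small. The expansions of the functions $F$ can now be inserted in \eqref{eq:reduce} and integrated term by term, with absolute convergence.

\subsection{The loop weight}\label{ss:weight}

Take two half-planes joined by one neck, and mark two points $a\pm\eps$ in the first. Regard these as a pointed hull with $A=\varnothing$ and $y=\pm1$. The surface is a disk, so the left side of \eqref{eq:reduce} is the constant $2^{-2h}$. The right side is a power series in $\eps$, plus $\eps^{h_2}$ times another. Since $h_2=8/\kappa-1$ is irrational, the second part vanishes.

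That part is obtained by applying $\Pi_2=1-e_1/n$ to the two points, before $\gl_\omega$. If a link pattern $\alpha$ joins the two points, then $\Pi_2\alpha=0$. Otherwise they are joined through segments. In that case $e_1$ closes one more loop, so $\gl_\omega\Pi_2\alpha=(1-\theta/n)\gl_\omega\alpha$. Hence
$$(1-\theta/n)\ \mu_\Sigma^{a-\eps,a+\eps}(\gamma\text{ meets }\sigma)=0 .$$
The mass is positive, so $\theta=n$. In particular, $\gl_\omega$ is composition in the Temperley--Lieb category.

\subsection{The propagator}

Across one neck, compose the diagram parts of $u_{j,k}(\xi)$ and $u_{j',k'}(\xi')$ through the segments. By \eqref{eq:schur}, the result vanishes unless $j=j'$. It is then $P_j\otimes t_{j,k,k'}(\omega)$, for a tensor $t_{j,k,k'}(\omega)\in V_j[k]\otimes V_j[k']$.

This space is finite-dimensional, and correlators separate states. So the norm of $t_{j,k,k'}(\omega)$ is controlled by finitely many glued products of correlators on the two sides. Propositions \ref{Prop:hull} and \ref{Prop:tail} show that these are integrable, and we can define
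$$t_{j,k,k'}=\int t_{j,k,k'}(\omega)\,m_T(d\omega).$$
Formula \eqref{eq:reduce} now takes the form \eqref{eq:main}, except that each neck carries $\sum_{j,k,k'}q^{h_j+(k+k')/2}t_{j,k,k'}$ in place of $\sum_{j,k}q^{h_j+k}\sum_vv\otimes v^*$.

The tensors $t_{j,k,k'}$ do not depend on the surface. We compute them on two half-planes joined by one neck, with arbitrary marked points $x,x'$, by comparison with \eqref{eq:sew0}. For $j\ne j'$ the difference $h_j-h_{j'}$ is irrational, so the power of $q$ determines $j$ and $k+k'$. Dilating $x$ by $s$ multiplies a term by $s^{-h|x|-h_j-k}$, which determines $k$. The two series therefore agree term by term. Since correlators separate states and gluing along $P_j$ is injective,
$$t_{j,k,k'}=\delta_{kk'}\sum_vv\otimes v^* .$$
This completes the proof of the main result.

\begin{Thm}\label{Thm:main}
Let $\kappa\in(8/3,4)$ satisfy \eqref{eq:dioph}.
\begin{enumerate}
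\item For every finite family of half-planes with points $x,a_e,b_e$, there is $q_0>0$ such that \eqref{eq:main} holds whenever $0<q_e<q_0$ for all $e$. The series over $(j_e),(k_e)$ converges absolutely in $\ell^1$.
\item For every compact bordered Riemann surface with marked boundary points, $\sum_\lambda Z_\lambda<\infty$, and each $\hat Z_\lambda$ is real-analytic on Teichm\"uller space. It is the analytic continuation of the coefficient of $\lambda$ in \eqref{eq:main}.
\end{enumerate}
\end{Thm}

For the last assertion, note that Teichm\"uller space is connected. As $x,a,b,q$ vary, the surfaces sewn from a single half-plane fill an open subset of it.

\subsection{Consequences}

\paragraph{Crossing symmetry.}
Suppose that each half-plane carries three insertions. Each correlator then takes values in a space of dimension at most one. The terms of \eqref{eq:main} with given $(j_e)$ add up to a spin network, times a product of structure constants, times the Virasoro block of the Schottky double with internal weights $h_{j_e}$. The left side does not depend on the decomposition. Hence the sums attached to different decompositions are analytic continuations of one another. This is open-channel crossing symmetry in every genus.

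\paragraph{Multiple SLE and loop soups.}
If $\lambda$ cuts $\Sigma$ into disks, its coefficient computes the multiple SLE partition function of \cite{Dub}. Examples are two arcs that fill a one-holed torus, and arcs that connect all the boundary components of a planar domain. The coefficient of the empty lamination computes the probability that every loop soup cluster is contained in a disk, in a domain with any finite number of holes.

\paragraph{The annulus.}
Take one half-plane, one neck and no marked points, and define $Q<1$ by $Q^{1/2}+Q^{-1/2}=|a-b|/\sqrt q$. The closure of $P_j$ is the Chebyshev polynomial $S_j(\ell)$ in the core loop $\ell$, where $S_0=1$, $S_1=\ell$ and $S_{j+1}=\ell S_j-S_{j-1}$. A quasi-primary vector of weight $\Delta>0$ and its derivatives contribute
$$\sum_{k\ge0}\binom{2\Delta+2k-1}{k}\Big(\frac q{(a-b)^2}\Big)^{\Delta+k}=\frac{Q^\Delta}{1-Q}.$$
So the sum over $V_j$ is its character, and we recover Cardy's formula:
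$$\cZ=\prod_{k\ge1}(1-Q^k)^{c-1}\sum_{j\ge0}Q^{h_j}(1-Q^{j+1})\,S_j(\ell).$$

\appendix

\section{Deformation of hulls}\label{app:hull}

We prove Proposition \ref{Prop:hull}. Any hull is a Carath\'eodory limit of slits that follow its boundary. The function $F$ is continuous under this approximation, with the points $y$ kept fixed, and all the bounds below are uniform. We may therefore assume that each $A_i$ is generated by a Loewner chain $\partial_tg_t=2/(g_t-W_t)$.

We use the following formula from \cite{LSW,LW}. Let $A'$ be a hull disjoint from $A=A_{t_0}$, and let $\phi_t$ uniformize $\H\setminus g_t(A')$. Then, with $S$ the Schwarzian derivative,
\begin{equation}\label{eq:schwarz}
\nu_\H(A;A')=-\frac13\int_0^{t_0}S\phi_t(W_t)\,dt.
\end{equation}
The quantity $\Lambda$ is the sum over $i$ of the masses between the $i$-th hull and the union of the later ones.

\medskip\noindent{\bf Complex scaling.}
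By reflection, $f_i=g_{A_i}^{-1}$ is holomorphic off $[-2\rho,2\rho]$, with $f_i(u)=u+O(\rho^2/|u|)$. Fix radial cutoffs $\chi_i$, equal to $1$ near $a_i$, with disjoint supports avoiding $x$. Put
$$k_\eps(u)=u+\sum_i\chi_i(u)\Big(a_i+\eps_if_i\Big(\frac{u-a_i}{\eps_i}\Big)-u\Big).$$
Take the Beltrami coefficient of $k_\eps$ on the annuli where the cutoffs vary, and extend it by $0$. For small complex $\eps$ it is smooth, small, and holomorphic in $\eps$. Let $\Psi_\eps(u)=u+O(1/u)$ solve the corresponding Beltrami equation. It is holomorphic in $\eps$. For $r$ small and $|\eps_i|\le2r$, the map $\Psi_\eps-\mathrm{id}$ is $\frac12$-Lipschitz.

For $\eps_i>0$, the map $\Psi_\eps\circ k_\eps^{-1}$ uniformizes $\H\setminus\bigcup M_iA_i$. Let $w$ list the points $x$ and $a_i+\eps_iy$. Then
\begin{equation}\label{eq:Fpsi}
F=e^{\frac c2\Lambda}\prod_i\eps_i^{hN_{\xi_i}}\prod_l\Psi_\eps'(w_l)^h\ \cZ(\Psi_\eps(w)).
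\end{equation}
The same construction applies to partially grown hulls. The integrand in \eqref{eq:schwarz} becomes $\eps_i^2\,S\Psi_{t,\eps}(a_i+\eps_iW_t)$, so $\Lambda$ is holomorphic and bounded. Thus \eqref{eq:Fpsi} continues $F$ to the universal cover of the punctured polydisk.

If all $|\arg\eps_i|\le\pi$, we reach $\Psi_\eps(w)$ from a real configuration by rotating the clusters one at a time, and then moving linearly from $w$ to $\Psi_\eps(w)$. Along this path, the real parts of any two points change order at most five times. In $B(\Psi_\eps(w))$, a pair inside one cluster contributes at most $C|y-y'|^{-2h}$ once the prefactors in \eqref{eq:Fpsi} are included. Any other pair contributes at most $C'$. The points of a cluster that were paired outside it can be paired among themselves, at a cost $(4\rho)^{2h}$ per pair. Lemma \ref{Lem:tube} therefore gives
\begin{equation}\label{eq:Fbound}
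\|F\|\le (C')^{N+1}e^{CN^2}\prod_iB(\xi_i).
\end{equation}
After increasing $C$ by $1$, the factor $(C')^{N+1}$ can be replaced by a constant $C'$.

\medskip\noindent{\bf The states.}
Apply (G2) to each cluster, in the coordinate given by its hull. It remains to expand $Y(v_1,\dots,v_m)$, defined as $e^{c\Lambda/2}$ times the correlator in $\H\setminus\bigcup M_iA_i$ of $\psi(x)$ and of fixed vectors $v_i$. Here $v_i$ is inserted at the zero of the coordinate $g_{M_iA_i}-a_i$. By the previous step, $Y$ is holomorphic near $\eps=0$.

Grow the hull $M_1A_1$ by a Loewner chain with driving function $W_t$. If all the insertions were fixed in the coordinate $z$, the Ward identity would give an insertion of $-2\phi_t'(W_t)^2\,\mathsf T$ at the tip, in the uniformizing coordinate. By \eqref{eq:schwarz}, the factor $e^{c\Lambda/2}$ adds $-\frac c6S\phi_t(W_t)$. The sum of the two is $-2\mathsf T(W_t)$ in the coordinate $g_t$.

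Keeping $v_1$ fixed in the coordinate $g_t$ cancels the modes $L_m$ with $m\ge-1$ in the expansion of $\mathsf T(W_t)v_1(a_1)$. Hence
$$\partial_tY(v_1,\dots)=-2\sum_{k\ge0}(W_t-a_1)^k\,Y(L_{-2-k}v_1,\dots).$$
After scaling, the $k$-th term carries $\eps_1^{k+2}$. Iterating, and treating the other hulls in the same way, we find that the Taylor series of $Y$ is
$$\Big\langle\psi(x)\prod_i\big(\eps_i^{L_0}G_{A_i}\eps_i^{-L_0}v_i\big)(a_i)\Big\rangle .$$
Here $G_A$ is the ordered exponential of $-2\sum_kW_t^kL_{-2-k}$ along the chain generating $A$. At each level it involves finitely many iterated integrals. These are bounded in terms of $\rho$, so for a general hull we may take a subsequential limit.

We define $u_{j,k}(\xi)$ as the level $k$ component of $G_A\sum_{k'}u^0_{j,k'}(y)$. This gives the expansion of $F$ near $\eps=0$.

Now apply $\Pi_{j_i}$ to the $i$-th cluster and divide by $\prod\eps_i^{h_{j_i}}$. The result is a power series near $0$, so it is single-valued and holomorphic in the whole polydisk. By \eqref{eq:proj}, \eqref{eq:Fbound} and Cauchy's inequalities, its coefficients satisfy the bound in part 1.

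\medskip\noindent{\bf General position.}
Fix a real $(M,x)$, and let $\Phi$ be the hydrodynamically normalized uniformization of $\H\setminus\bigcup M_iA_i$. Outside the closed disks $M_i(\rho\D)$, the maps $\Phi$ range over a compact family of univalent functions.

For complex $(\tilde M,\tilde x)$ near $(M,x)$, use cutoffs to build a map $k$ that equals $\tilde M_iM_i^{-1}$ near the $i$-th disk and translates each point of $x$ to the corresponding point of $\tilde x$. Let $\Psi$ solve the Beltrami equation of $k\circ\Phi^{-1}$, with coefficient extended by $0$. For real parameters, the new domain is uniformized by $\Psi\circ\Phi\circ k^{-1}$. As before, $\Psi$ is holomorphic in the parameters and uniformly $C^1$-close to the identity. In \eqref{eq:schwarz}, the integrand changes by $S\Psi_t(\phi_t(W_t))\,\phi_t'(W_t)^2$, which is holomorphic and bounded.

At the base point, the contribution of a pair to $B$, with its Jacobians, is $H^h$. For a pair on one hull, $H\le(y-y')^{-2}$ by domain monotonicity. For any other pair, $H\le C'$ by Koebe's quarter theorem, since the two points have disjoint coordinate neighborhoods of definite size.

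Lemma \ref{Lem:tube} thus gives \eqref{eq:Fbound} on a fixed complex neighborhood. At its real points, \eqref{eq:real} gives the same bound without the factor $e^{CN^2}$. Apply the two-constants theorem on complexified real lines. On a smaller neighborhood, it replaces $e^{CN^2}$ by $e^{\delta N^2/2}$, which proves part 2.

\section{The number of strands}\label{app:tail}

We prove Proposition \ref{Prop:tail}. In the first two steps, $A\subset\D$ is a hull, $D=\H\setminus A$, and the marked prime ends lie in $\D$. We put $Q=\{z\in\H:e^{\delta/2}<|z|<e^\delta\}$.

\medskip\noindent{\bf One curve.}
Let $V\subset Q$ be the corridor between two disjoint crossings of $Q$, conformally equivalent to $(0,L)\times(0,1)$. Let $D'\subset D$ be simply connected, agree with $D$ near $x$ and $y$, and avoid the two sides of $V$. We claim that
\begin{equation}\label{eq:one}
\mu_{D'}^{x,y}(\gamma\text{ crosses }V)\le C(1+\delta^{-1})\,e^{-\pi L/4}\,H_D(x,y)^h .
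\end{equation}
We may assume $L\ge5$. Let $\vartheta$ be the argument of a conformal map from $(D',x,y)$ to $(\H,0,\infty)$, and let $\varrho$ be the hyperbolic density of $D'$. Then $|\nabla\vartheta|=\varrho\sin\vartheta$. By the boundary estimate of \cite{AK}, SLE comes within hyperbolic distance $1$ of $z$ with probability at most $C(\sin\vartheta(z))^{8/\kappa-1}\le C\sin\vartheta(z)$.

Work in the rectangle, and let $V_0$ be its central unit square. A crossing curve meets each vertical segment of $V_0$. From the meeting point, that segment runs to $\partial D'$. So at least one unit of its hyperbolic length lies within distance $1$ of the curve. By Fubini's theorem, the crossing probability $P$ satisfies
$$P\le C\int_{V_0\cap D'}|\nabla\vartheta| .$$

Let $u_x,u_y$ be the Poisson kernels of $D'$, normalized so that $u_x=\Im\frac{-1}{z-x}$ in $\H$. A computation in $\H$ gives $H_{D'}(x,y)|\nabla\vartheta|^2=|\nabla u_x||\nabla u_y|$. Extended by $0$, these kernels are subharmonic on $(0,L)\times\R$. The Cauchy--Schwarz and Caccioppoli inequalities, followed by the maximum principle in the rectangle, give
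$$P^2H_{D'}(x,y)\le Ce^{-\pi L}\,\sup_Qu_x\,\sup_Qu_y .$$

Use the coordinate $g_A$ at $x$ and $y$, so that $H_D(x,y)\ge1/16$. Koebe's growth theorem gives $|g_A(z)-g_A(x)|\ge|z|(1-|z|^{-1})^2$. By domain monotonicity, both suprema are then at most $C(1+\delta^{-2})$. Since $h\ge1/4$, we have $PH_{D'}^h\le H_D^h\,(P^2H_{D'}/H_D)^{1/4}$, and \eqref{eq:one} follows.

\medskip\noindent{\bf Many curves.}
Consider the multiple SLE measure for a link pattern on $N$ points $y$ of $D$, with one more point at infinity if $N$ is odd. We claim that the mass of the event that $2l+1$ of the bounded arcs reach $|z|=e^\delta$ is at most
\begin{equation}\label{eq:many}
N^{2l+1}\big(C(1+\delta^{-1})\big)^l\,e^{-\delta l^2/8}\,B(y).
\end{equation}

Choose these arcs $\gamma_1,\dots,\gamma_{2l+1}$, listed in the angular order of their first crossings of $Q$. There are at most $N^{2l+1}$ choices. Integrate out the other arcs using $Z_\alpha\le\prod H^h$ and domain monotonicity.

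The first crossings of the odd-numbered arcs bound $l$ disjoint corridors. Their extremal lengths satisfy $\sum1/L_i\le2\pi/\delta$, so $\sum L_i\ge\delta l^2/(2\pi)$. Integrate out the even-numbered arcs one at a time using \eqref{eq:one}, and then the odd-numbered ones. This proves \eqref{eq:many}.

\medskip\noindent{\bf Conclusion.}
Consider $\M_\H$, either with no marked points or with marked points $0$ and $\infty$. Both are probability measures. Let $N(t)$ be the number of tips of the cut with parameter $t$; it is finite.

Follow a segment with parameter $t+\delta$ from its last visit to $\sigma$ out to one of its tips. It passes through a tip with parameter $t$, and then runs along an arc of the corresponding cut domain. Thus $N(t)$ is non-increasing, and on one of the two sides at least $N(t+\delta)/4$ arcs reach the level $t+\delta$.

Given the cut with parameter $t$, the arcs follow the multiple SLE measures, weighted by powers of $\theta$ and normalized. By \eqref{eq:real}, the normalizing constant is at least $C^{-N(t)}B(\omega)$. So \eqref{eq:many} gives, for some $\beta_0>0$ and all $N\ge40$,
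$$\mathbb P\big(N(t+\delta)\ge N,\ N(t)<2N\big)\le\big(CN(1+\delta^{-1})\big)^{CN}e^{-\beta_0\delta N^2}.$$

Put $t_0=T$ and $t_{i+1}=t_i-2^{-i/2}T/8$, so that $t_i>T/2$ for all $i$. Suppose that $N(T)\ge N_0$. Since $N(T/2)$ is finite, there is a last $i$ with $N(t_i)\ge2^iN_0$. The event above then occurs with $t=t_{i+1}$, $\delta=t_i-t_{i+1}$ and $N=2^iN_0$. Here $\delta N^2=2^{3i/2}TN_0^2/8$, which dominates the logarithm of the prefactor uniformly in $i$ when $N_0$ is large. Summing over $i$,
$$\mathbb P(N(T)\ge N_0)\le e^{-\beta_0TN_0^2/16}\qquad\text{for all $N_0$ large enough in terms of }T.$$

Finally, the law of $\omega$ has density at least $C^{-N(\omega)}B(\omega)$ with respect to $m_T$, by the decomposition proved for Proposition \ref{Prop:cut} and by \eqref{eq:real}. This holds under the first of our two measures when each side has an even number of tips, and under the second when each side has an odd number. Proposition \ref{Prop:tail} follows, with $\beta=\beta_0/32$.

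\end{document}
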